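\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\dE}{\mathbb E}
\newcommand{\dC}{\mathbb C}
\newcommand{\dR}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\veps}{\varepsilon}

\title{Sine process universality for unitary matrices with exchangeable rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be a given unitary matrix and $M$ a uniform permutation matrix. We prove that the energy-averaged local eigenvalue statistics of $MQ$ converge to those of the circular unitary ensemble, assuming only that $Q$ stays away from the permutation matrices with phases. If $M$ is a uniform matching and $Q$ is symmetric with zero diagonal, the limit is that of the circular orthogonal ensemble. We deduce the Bohigas--Giannoni--Schmit conjecture for quantum graphs built on random regular graphs of fixed degree, either directed or without backscattering.
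\end{abstract}

\section{Introduction}

\subsection{Model and main result}

Let $[n]=\{1,\dots,n\}$ and let $Q$ be a unitary matrix of size $n$. Let $\sigma$ be a random permutation of $[n]$, with matrix $M_{xy}=\mathbf 1(\sigma(x)=y)$. We study
$$P=MQ$$
in two models, labelled by their Dyson index.
\begin{itemize}
\item[] $\beta=2$: $\sigma$ is uniform in the symmetric group, and $Q$ is arbitrary.
\item[] $\beta=1$: $n$ is even, $\sigma$ is a uniform matching (an involution without fixed point), and $Q$ is symmetric, $Q^T=Q$, with zero diagonal.
\end{itemize}
The matrix $B=(|Q_{xy}|^2)$ is bistochastic. Its normalized Hilbert--Schmidt norm is
$$\rho=\Big(\frac1n\sum_{x,y}|Q_{xy}|^4\Big)^{1/2}.$$
We have $\rho\le1$, with equality exactly when $Q$ is \emph{monomial}, that is, has one non-zero entry per row.

Let $e^{i\theta_1},\dots,e^{i\theta_n}$ be the eigenvalues of $P$, with $0\le\theta_1\le\dots\le\theta_n<2\pi$. The spectrum seen from the energy $\theta$, at the scale of the mean spacing, is the point measure
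$$\xi_\theta=\sum_{k=1}^n\sum_{j\in\mathbb Z}\delta_{\frac{n}{2\pi}(\theta_k-\theta)+nj}.$$
Point measures carry the vague topology. For the circular unitary ensemble (CUE, $\beta=2$) and the circular orthogonal ensemble (COE, $\beta=1$), $\xi_0$ converges in law to the process $\Sine_\beta$ \cite{Mehta}. This process is simple, stationary, symmetric under reflection and of intensity one. It is ergodic, since its correlation functions factorize at large distances.

\begin{theorem}\label{th:main}
Consider either model, with $Q=Q_n$ such that $\limsup_n\rho<1$. For every bounded continuous function $F$ on point measures, in probability as $n\to\infty$,
$$\frac1{2\pi}\int_0^{2\pi}F(\xi_\theta)\,d\theta\longrightarrow\dE F(\Sine_\beta).$$
\end{theorem}

The left-hand side is a function of a single sample of $\sigma$. In particular, a single sample exhibits the Gaudin--Mehta law $\mu_\beta$, which is the law of a typical gap of $\Sine_\beta$.

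\begin{corollary}\label{cor:gap}
Under the same assumptions, the empirical law of the gaps $\frac n{2\pi}(\theta_{k+1}-\theta_k)$, $1\le k<n$, converges weakly to $\mu_\beta$ in probability.
\end{corollary}

No sparsity, delocalization or genericity of $Q$ is required. For example, the discrete Fourier matrix has only four distinct eigenvalues, but after a shuffle of its rows it has CUE statistics. The same holds for a direct sum of $2\times2$ Hadamard blocks, which has two non-zero entries per row. We also prove that typical eigenvectors have Gaussian coordinates (Proposition~\ref{prop:gauss}).

None of the restrictions can simply be removed. If $Q$ is monomial, the spectrum is a union of arithmetic progressions, one for each cycle. If $Q$ is real, the spectrum is symmetric about $\theta=0$, so some energies must be excluded or averaged out. If $\sigma$ is a matching and $Q_{xx}=1$ for a positive proportion of the indices, then $\pm1$ are eigenvalues with multiplicity of order $n$.

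Bordenave, Qiu and Zhang \cite{BQZ} studied bistochastic matrices with shuffled rows. Under sparsity and regularity assumptions, they bounded the second eigenvalue of $MB$ by $(1+o(1))\rho$. They also suggested comparing $M$ with a Haar unitary matrix. For related macroscopic results on random digraphs, see \cite{BZ,HH}. Theorem~\ref{th:main} establishes this comparison at the scale of individual eigenvalues, when the shuffled matrix is unitary. Its hypothesis is the condition under which the bound of \cite{BQZ} gives a spectral gap. Tanner \cite{Tanner} conjectured that a unitary matrix multiplied by independent random phases has circular ensemble statistics when the associated bistochastic matrix has a large enough gap. Theorem~\ref{th:main} gives his conclusion for shuffled matrices, with or without the phases.

The closest universality results concern Hermitian matrices on random regular graphs. Bourgade and Huang \cite{BH} treat degrees at least polylogarithmic in $n$. The preprints \cite{O1,O2} treat the adjacency matrix in fixed degree and its weak diagonal perturbations. Those two results hold at a fixed energy and are not contained in ours. Here the energy is averaged, but the local structure $Q$ is arbitrary.

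\subsection{Quantum graphs}

Call \emph{edges} the singletons $\{x\}$ when $\beta=2$, and the pairs $\{x,\sigma(x)\}$ when $\beta=1$. Give the edges independent lengths, with a common atomless law on a compact subinterval of $(0,\infty)$. Let $\Lambda$ be the diagonal matrix whose entry $\Lambda_{xx}$ is the length of the edge containing $x$. The spectrum of the \emph{quantum graph} is the family $(k_j)$ of zeros, with multiplicity, of
$$k\mapsto\det(I-e^{ik\Lambda}P).$$
These zeros are real, and their mean density is $\tr\Lambda/2\pi$.

\begin{theorem}\label{th:qg}
Under the assumptions of Theorem~\ref{th:main}, for every bounded continuous $F$, the spectral average
$$\lim_{T\to\infty}\frac1T\int_0^TF\Big(\sum_j\delta_{\frac{\tr\Lambda}{2\pi}(k_j-k)}\Big)\,dk$$
exists almost surely. It converges in probability to $\dE F(\Sine_\beta)$ as $n\to\infty$.
\end{theorem}

Take $Q=I\otimes A$, where $A$ is a fixed non-monomial unitary matrix of size $d$. For $\beta=2$, the $k_j$ are the eigenvalues of $-i\,d/dx$ on a random $d$-regular metric digraph, with vertex condition $A$. For $\beta=1$, the graph is a random $d$-regular undirected graph and the vertices do not backscatter, as in \cite{HSW}. If $A$ is moreover real, the non-zero $k_j^2$ are the non-zero eigenvalues of a self-adjoint Laplacian on this graph. The result survives conditioning the graph to be simple, since that event has probability bounded below.

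Bohigas, Giannoni and Schmit \cite{BGS} conjectured that quantized chaotic systems have random matrix statistics. Kottos and Smilansky \cite{KS} proposed quantum graphs as a test case, and there are non-rigorous derivations by supersymmetry \cite{GA,PW}. We know of no earlier proof for quantum graphs with vertex conditions of bounded degree. Theorem~\ref{th:qg} does not cover Kirchhoff conditions, which backscatter, nor deterministic graphs.

\subsection{Quantized shuffle-and-fold maps}

In \cite{BQZ}, the map $x\mapsto rx \bmod 1$ is composed with a random permutation of $n$ equal intervals, and the mixing rate is bounded by $1/\sqrt r+o(1)$. If $r\ge2$ divides $n$, the transition matrix of $x\mapsto rx$ is $(|Q_{xy}|^2)$, where $Q$ is made of Fourier blocks of size $r$. This $Q$ is a quantization of the map in the sense of \cite{PZK}, and $\rho=1/\sqrt r$. By Theorem~\ref{th:main}, the quantization of a typical shuffle-and-fold map has CUE statistics.

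\subsection{Strategy of proof of Theorem \ref{th:main}}

We cut a fixed number of random edges and consider the scattering matrix $\Sigma$ of the resulting open system. Its law is invariant under permutations of the cut ends (Section~\ref{sec:scat}). In Section~\ref{sec:perm}, this symmetry gives a local law at every scale above the mean spacing. It follows that eigenvectors do not lose mass to small sets.

In Section~\ref{sec:ent}, we show that the eigenvectors in a microscopic window are jointly Gaussian. The method is that of Backhausz and Szegedy \cite{BS} for random regular graphs: add a Gaussian wave, bound the entropy by counting, and run the heat flow. For the heat flow we use the Fisher information argument of \cite{CC}.

Gaussianity makes the limit law of $\Sigma$ invariant under a continuous group of conjugations. Together with the permutations, this forces $\Sigma$ to follow a circular ensemble. In Section~\ref{sec:end}, we recover the eigenvalues of $P$ from those of $\Sigma$. That step follows the description of invariant infinite matrices by their corners in \cite{OV,BO}. The use of analyticity under energy averages goes back to \cite{MPS}; see also \cite{AW}.

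Throughout, $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm.

\section{Scattering decomposition}\label{sec:scat}

From now on, $\theta$ is uniform on $[0,2\pi)$ and independent of $\sigma$. Let $\lambda_k\in(-n/2,n/2]$ be congruent to $\frac n{2\pi}(\theta_k-\theta)$ modulo $n$. Given $\sigma$, each $\lambda_k$ is uniform on this interval.

Let $(\psi_k)$ be an orthogonal eigenbasis of $P$, depending only on $\sigma$, with $\|\psi_k\|^2=n$. When $\beta=1$, the antiunitary involution $\psi\mapsto M\bar\psi$ conjugates $P$ to $P^{-1}$. We may and do require $M\psi_k=\bar\psi_k$ in that case.

Fix an even integer $m\ge4$. Let $S$ be a list of $m$ indices obtained by drawing distinct edges uniformly at random. When $\beta=1$, the two indices of an edge are listed consecutively, in random order. For $|z|<1$, set
$$G(z)=(I+zP)(I-zP)^{-1},\qquad
\Sigma(z)=zP_{SS}+z^2P_{SS^c}(I-zP_{S^cS^c})^{-1}P_{S^cS}.$$
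When $\beta=1$, let $M_0=M_{SS}$ be the standard matching of $[m]$. Then $\Sigma=M_0W$, where $W$ is the symmetric matrix
\begin{equation}\label{eq:W}
W(z)=zQ_{SS}+z^2Q_{SS^c}(M_{S^cS^c}-zQ_{S^cS^c})^{-1}Q_{S^cS}.
\end{equation}

\begin{lemma}\label{le:scat}
The function $\Sigma$ is holomorphic near the closed unit disc, vanishes at $0$, and is unitary on the circle. For $|z|<1$,
\begin{equation}\label{eq:cayley}
G_{SS}=(I+\Sigma)(I-\Sigma)^{-1},\qquad \Sigma=I-2(I+G_{SS})^{-1}.
\end{equation}
Let $\pi$ be a permutation matrix of size $m$. If $\beta=2$, then $\pi\Sigma$ has the law of $\Sigma$. If $\beta=1$, then $\pi W\pi^T$ has the law of $W$.
\end{lemma}

\begin{proof}
Extend a vector $v_S$ by $v_{S^c}=(I-zP_{S^cS^c})^{-1}zP_{S^cS}v_S$. Then $zPv=(\Sigma v_S,v_{S^c})$. So $\Sigma$ is a contraction in the disc, and it is unitary at all but finitely many points of the circle. A rational function bounded in the disc has no pole on the circle. The identities \eqref{eq:cayley} are the Schur complement formula.

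If $\beta=2$, permuting the rows of $P$ indexed by $S$ preserves the law of $P$ and permutes the rows of $\Sigma$. If $\beta=1$, $W$ depends only on the list $S$ and on the matching of $S^c$. The law of this pair is invariant under reordering $S$.
\end{proof}

\section{Computations on random permutations and matchings}\label{sec:perm}

\subsection{Backscattering}

When $\beta=1$, the symmetry in Lemma~\ref{le:scat} does not control the diagonal of $W$. We show that it stays small while the edges are closed.

\begin{lemma}\label{le:back}
If $\beta=1$, then $\lim_{m\to\infty}\limsup_{n\to\infty}\dE|W(e^{-i\theta})_{11}|^2=0$.
\end{lemma}

\begin{proof}
Reveal the pairs of $\sigma$ in a uniformly random order. When $m$ indices remain, let $W=W_m$ be the matrix \eqref{eq:W} for these indices, at $z=e^{-i\theta}$. Thus $W_n=zQ$, and the next pair $(i,j)$ is uniform given the past. Put
$$d_k=W_{kk},\qquad c_k=(W^2)_{kk},\qquad q_k=\sum_l|W_{kl}|^4.$$
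Let $\tau,c,q,V$ be the averages over $k$ of $d_k,c_k,q_k,|d_k|^2$.

\medskip\noindent\emph{One step.}
Let $W^\circ$ be $W$ with the rows and columns $i,j$ set to zero. Let $a,b$ be the columns $i,j$ of $W$ with the entries $i,j$ set to zero, and let $s=W_{ij}$. The next matrix, padded with zeros, is
$$W'=W^\circ+\frac{(1-s)(ab^T+ba^T)+d_jaa^T+d_ibb^T}{(1-s)^2-d_id_j}.$$
The denominator is holomorphic in $z$ and equals $1$ at $0$, so it is non-zero for almost every $\theta$. Set $L=ab^T+ba^T$ and $\veps=|s|+|d_id_j|$. Then
\begin{equation}\label{eq:step}
W'=W^\circ+L+d_jaa^T+d_ibb^T+E,\qquad \operatorname{rank}E\le2,\quad\|E\|\le C\veps.
\end{equation}
For $\veps\ge1/10$, the bound on $E$ holds because $W'$ and $W^\circ$ are contractions.

For $X\in\{\tau,c,q,V\}$, write $\partial X=\frac{m-2}2\dE[X'-X]$, where the expectation is over $(i,j)$. Equivalently, $\partial X$ is $X$ plus half the mean increment of $mX$. We claim that
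\begin{equation}\label{eq:drift}
\begin{aligned}
\partial c&=-c+c^2+O(V^{1/2}+m^{-1/2}),&\quad \partial\tau&=c\tau+O(V+m^{-1/2}),\\
\partial q&=-q+q^2+O(V^{1/2}+m^{-1/2}),&\partial V&\le C(qV+|\tau|V^{1/2}+V^{3/2}+m^{-1/2}).
\end{aligned}
\end{equation}
We use repeatedly that $\dE|A_{ij}|^2\le C\|A\|^2/m$ for any matrix $A$, and that $\dE\sum_k|a_kb_k|^2\le C/m$. Put $\veps'=|s|+|d_i|+|d_j|$. By \eqref{eq:step}, the increments of $m\tau$ and $mc$ are respectively
\begin{gather*}
-d_i-d_j+d_jc_i+d_ic_j+2(W^2)_{ij}+O(\veps),\\
-2c_i-2c_j+2c_ic_j+4(W^3)_{ij}+2((W^2)_{ij})^2+O(\veps').
\end{gather*}
This gives the first line of \eqref{eq:drift}.

If $A$ has bounded norm, then so does the matrix $(|A_{kl}|^2\bar A_{kl})$, by the Schur test. Call it $K$ when $A=W$. It follows that a perturbation of rank two and norm $O(\veps')$ changes $\sum|A_{kl}|^4$ by $O(\veps')$. Expanding $\sum|W^\circ_{kl}+L_{kl}|^4$, we find that the increment of $mq$ is
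$$-2q_i-2q_j+2q_iq_j+O\Big(\veps'+|(WKW)_{ij}|+\sum_k|a_kb_k|^2+\Big(\sum_{k,l}|W_{kl}L_{kl}|^2\Big)^{1/2}\Big).$$
The last double sum has mean $O(1/m)$. This gives $\partial q$.

The event $\veps\ge1/10$ has probability $O(V^2+1/m)$, and the increment of $mV$ is bounded. Outside this event, for $k\ne i,j$,
$$\Delta_k:=d_k'-d_k=(d_j+O(\veps))a_k^2+(d_i+O(\veps))b_k^2+\gamma a_kb_k,$$
where $\gamma$ is bounded and does not depend on $k$. The increment of $mV$ is
$$-|d_i|^2-|d_j|^2+\sum_k\big(2\re\bar d_k\Delta_k+|\Delta_k|^2\big).$$
We have $\dE\sum|\Delta_k|^2\le C(qV+V^2+1/m)$. Next, $\sum\bar d_ka_kb_k$ is within $O(|s|)$ of the $(i,j)$ entry of a bounded matrix. Finally, since $(|W_{kl}|^2)$ is bistochastic,
$$\Big|\dE\, d_j\sum_k\bar d_ka_k^2\Big|+\dE\,\veps\sum_k|d_k||a_k|^2\le C(|\tau|V^{1/2}+V^{3/2}+m^{-1/2}),$$
and likewise with $(d_i,b)$ in place of $(d_j,a)$. This completes the proof of \eqref{eq:drift}.

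\medskip\noindent\emph{Iteration.}
Initially $\tau=V=0$, $q=\rho^2$ and $c=e^{-2i\theta}\tr(Q^2)/n$. For small $\delta$ and large $n$, we have $q\le1-\delta$ and $|1-c|\ge\delta$, except with probability $O(\delta)$. Each of the four quantities moves by $O(1/m)$ at each step. By Doob's inequality on dyadic blocks, their martingale parts are at most $m^{-1/3}$ in modulus for all $m\ge m_0$, except with probability $O(m_0^{-1/3})$. We work on these events, and let constants depend on $\delta$.

Suppose that $m\ge m_0$ and that $V_{m'}\le m'^{-1/4}$ at all earlier stages $m'>m$. In the time $t=\log(n/m')$, and after subtracting the martingale parts, $c$ and $q$ follow an Euler scheme for $\dot u=-u+u^2$, with error $O(m'^{-1/8})$ in the drift. The exact solution is
$$u(t)=\frac{u_0e^{-t}}{1-u_0+u_0e^{-t}}.$$
So for large $n$, both quantities have modulus at most $1/4$ after a time depending only on $\delta$. From then on, each step multiplies the modulus by at most $1-1/m'$, up to an additive error $O(m'^{-9/8})$. For large $m_0$, it follows that
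$$\sum_{m'>m}\frac{|c_{m'}|+q_{m'}}{m'}\le C.$$
Gronwall's lemma applied to \eqref{eq:drift} now gives $|\tau_{m'}|\le Cm'^{-1/4}$ for $m'\ge m$, and then $V_m\le Cm^{-1/3}$. This is less than $m^{-1/4}$ when $m_0$ is large. By induction, $V_m\le m^{-1/4}$ for all $m\ge m_0$. Since $V\le1$ and $\dE|W_{11}|^2=\dE V_m$, the lemma follows.
\end{proof}

\subsection{Local law}

\begin{proposition}\label{prop:local}
Let $r=r_n\in[0,1)$ satisfy $n(1-r)\to\infty$. For fixed $m$, $G(re^{-i\theta})_{SS}\to I$ in probability.
\end{proposition}

\begin{proof}
By Parseval's identity,
$$\dE\|G-I\|_F^2=4n\sum_{t\ge1}r^{2t}\le\frac{4n}{1-r}=o(n^2).$$
Let $G^0$ be obtained from $G_{SS}$ by setting to zero the entries that connect distinct edges. Then $\dE\|G_{SS}-G^0\|_F^2\to0$. Both matrices have non-negative real part. So $\Sigma^0=I-2(I+G^0)^{-1}$ satisfies $\|\Sigma-\Sigma^0\|\le2\|G_{SS}-G^0\|$. Hence the entries of $\Sigma$ that connect distinct edges tend to $0$ in $L^2$.

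If $\beta=2$, all entries of $\Sigma$ have the same law by Lemma~\ref{le:scat}. Thus $\Sigma\to0$, and \eqref{eq:cayley} concludes.

If $\beta=1$, Lemma~\ref{le:scat} shows that all off-diagonal entries of $W$ tend to $0$ in $L^2$. By subharmonicity, $\dE|W(re^{-i\theta})_{11}|^2\le\dE|W(e^{-i\theta})_{11}|^2$. So, by Lemma~\ref{le:back}, the first $2\times2$ block of $\Sigma^0$ tends to $0$ as $n\to\infty$ and then $m\to\infty$. The law of this block does not depend on $m$. Therefore each block of $G^0$ tends to $I$.
\end{proof}

Take $r=1/2$ and use Parseval's identity again. For each fixed $t\ge1$ and a uniform index $x$, we get
\begin{equation}\label{eq:return}
\dE|(P^t)_{xx}|^2\to0,\qquad\text{and, if }\beta=1,\qquad\dE|(P^t)_{x\sigma(x)}|^2\to0.
\end{equation}

\begin{lemma}\label{le:ui}
We have
$$\lim_{A\to\infty}\limsup_{n\to\infty}\ \dE\,\frac1{n^2}\sum_{k,x}|\psi_k(x)|^2\,\mathbf 1(|\psi_k(x)|>A)=0.$$
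\end{lemma}

\begin{proof}
Let $r=1-\eta/n$, let $x$ be uniform, and let $p_r$ be the Poisson kernel, normalized to have mean one. Then
$$X:=\re G(re^{-i\theta})_{xx}=\frac1n\sum_k|\psi_k(x)|^2p_r(\theta_k-\theta).$$
Let $Z$ be the part of this sum where $|\psi_k(x)|>A$. The expectation in the lemma is $\dE Z$, and $Z\le|X-1|+\min(Z,2)$.

Since $\dE X=1$, we have $\dE|X-1|=2\dE(1-X)_+$. By Proposition~\ref{prop:local}, this vanishes as $n\to\infty$ and then $\eta\to\infty$.

The sum $Z$ has at most $n/A^2$ terms. The probability that one of them has $|\lambda_k|\le R$ is therefore at most $2R/A^2$. The terms with $|\lambda_k|>R$ have total mean $O(\eta/R)$. So $\dE\min(Z,2)\le4R/A^2+C\eta/R$. Let $A$, then $R$, then $\eta$ tend to infinity.
\end{proof}

\section{Entropy method}\label{sec:ent}

Let $\cN_t$ be the law on $\dC^K$ of $K$ independent centered circular complex Gaussian variables of variance $t$. A centered Gaussian law on $\dC^K$ is called \emph{circular} if $\dE yy^T=0$.

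\begin{proposition}\label{prop:gauss}
Fix $R>0$, and let $K$ be the number of $k$ with $|\lambda_k|\le R$. Let $\kappa_n$ be the empirical law, over $x\in[n]$, of $(\psi_k(x))_{|\lambda_k|\le R}\in\dC^K$. Then the Prokhorov distance between $\kappa_n$ and $\cN_1$ tends to $0$ in probability.
\end{proposition}

We treat both models in one setting. Let $W$ be a deterministic symmetric unitary matrix of size $N$, with zero diagonal, such that
\begin{equation}\label{eq:hypW}
\limsup_{N\to\infty}\frac1N\sum_{a,b}|W_{ab}|^4<1,\qquad\limsup_{N\to\infty}\frac1N\re\tr W^2<1.
\end{equation}
There are two cases. In the first, $[N]$ is a single \emph{class} and $\mathcal M$ is the set of all its matchings. In the second, $[N]$ is split into two classes of equal size, $W_{ab}=0$ within a class, and $\mathcal M$ is the set of matchings between the classes. For $M\in\mathcal M$, let $a^*$ be the partner of $a$, and put $U=MW$. Define the real subspace
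$$\cW=\{y\in\dC^N:Wy=\bar y\}.$$
It has real dimension $N$. For $y\in\cW$, we have $(Uy)_a=\overline{y_{a^*}}$. An element $y$ of $\cW^K$ has coordinates $y_a\in\dC^K$.

\begin{proposition}\label{prop:ent}
Fix $K$ and a centered law $\kappa$ on $\dC^K$. Let $\mathcal A\subset\mathcal M$ satisfy $|\mathcal A|\ge e^{-o(N)}|\mathcal M|$. Suppose that, uniformly over $M\in\mathcal A$:
\begin{enumerate}
\item[(i)] for each $t\ge1$, $\sum_a(|(U^t)_{aa}|+|(U^t)_{aa^*}|)=o(N)$;
\item[(ii)] there is $v=v(M)\in\cW^K$ with $\|v\|^2=O(N)$ and $\|Uv-v\|^2=o(N)$, whose empirical law on the first class converges weakly to $\kappa$.
\end{enumerate}
Then $\kappa$ is a circular Gaussian law.
\end{proposition}

By (ii), the limit law on the class of $a^*$ is the complex conjugate of the limit law on the class of $a$.

Let $\Gamma$ be a standard Gaussian vector of the real Euclidean space $\cW^K$. Each of its $K$ independent components $\gamma$ satisfies $\dE\gamma\gamma^*=I$ and $\dE\gamma\gamma^T=\bar W$. Since $W$ has zero diagonal, each $\Gamma_a$ has law $\cN_1$.

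Fix $r\in(0,1)$ and set
$$C_r=(1-r^2)|I-rU|^{-2}=\sum_{t\in\mathbb Z}r^{|t|}U^t.$$
The map $y\mapsto\overline{Wy}$ conjugates $U$ to $U^{-1}$, so $C_r^{1/2}$ preserves $\cW$. Take $M$ uniform in $\mathcal A$ and independent of $\Gamma$, and define
$$Y=v(M)+C_r^{1/2}\Gamma\in\cW^K.$$
Let $f_a$ be the law of $Y_b$, for $b$ uniform in the class of $a$. Writing $h$ for differential entropy, put
$$\cD(Y)=\frac12\sum_ah(f_a)+\frac{NK}2\log2-h(Y).$$
Proposition~\ref{prop:ent} follows from Lemmas~\ref{le:count} and~\ref{le:heat} below, by taking $r$ close to $1$.

\subsection{Counting matchings}

\begin{lemma}\label{le:count}
We have $\limsup_N\cD(Y)/N\le C(1-r)$, where $C$ does not depend on $r$.
\end{lemma}

\begin{proof}
Given $M$, each component of $C_r^{1/2}\Gamma$ has covariance $C_r$ and pseudo-covariance $C_rU^*M$. By (i), their diagonal entries tend to $1$ and $0$ respectively, for all but $o(N)$ indices. The norm of $C_r$ is bounded. By Gaussian concentration, the empirical law of $Y$ on the first class converges in probability to
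$$f=\kappa*\cN_1.$$
On the second class, if there is one, it converges to the conjugate law. Entropy is upper semicontinuous on laws with bounded second moment, so $\limsup h(f_a)\le h(f)$.

By (i), $\log|\det(I-rU)|=o(N)$. Hence
\begin{equation}\label{eq:cond}
h(Y\mid M)=\frac{NK}2\log\big(2\pi e(1-r^2)\big)+o(N).
\end{equation}

We now bound the mutual information $I(Y;M)$ from below. Fix a finite partition of $\dC^K$. Record, in a table, the empirical law over the first class of the pair of cells containing $Y_a$ and $Y_{a^*}$. There are polynomially many tables. Given $Y$, Stirling's formula shows that the proportion of $\mathcal M$ which produces a given table is $\exp(-\frac N2J+O(\log N))$, where $J$ is the mutual information of that table. Since $\log|\mathcal A|=\log|\mathcal M|-o(N)$, we get
\begin{equation}\label{eq:mi}
I(Y;M)\ge\frac N2\,\dE J-o(N).
\end{equation}

Pass to a subsequence along which the empirical law of $(Y_a,\overline{Y_{a^*}})$ on the first class converges in distribution. Let $(y,y')$ follow the random limit law. Both $y$ and $y'$ have law $f$. The matrix $(I-rU)C_r^{1/2}$ is $\sqrt{1-r^2}$ times a unitary matrix, and $(I-rU)v=(1-r)v+o(\sqrt N)$. Therefore, almost surely, one of $|y-ry'|^2$ and $|y'-ry|^2$ has mean at most $K\veps^2$, where
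$$\veps^2=1-r^2+C(1-r)^2.$$
Gaussian laws maximize entropy for a given variance, so $I(y;y')\ge h(f)-K\log(\pi e\veps^2)$.

Let $N\to\infty$ in \eqref{eq:mi}, and then refine the partition along dyadic cubes. By monotone convergence,
$$I(Y;M)\ge\frac N2\big(h(f)-K\log(\pi e\veps^2)\big)-o(N).$$
Adding \eqref{eq:cond} gives $\cD(Y)\le\frac{NK}2\log\frac{\veps^2}{1-r^2}+o(N)$, which proves the lemma.
\end{proof}

\subsection{Heat flow}

\begin{lemma}\label{le:heat}
If $\kappa$ is not a circular Gaussian law, then $\liminf_N\cD(Y)/N\ge c$, where $c>0$ does not depend on $r$.
\end{lemma}

\begin{proof}
Let $Y_t=Y+\sqrt t\,\Gamma'$, where $\Gamma'$ is an independent copy of $\Gamma$. Set
$$\varphi_a=-\nabla\log(f_a*\cN_t),\qquad\Phi=\big(\varphi_a(Y_{t,a})\big)_a,\qquad J=\dE\|\Phi\|^2.$$
Thus $J$ is the sum over $a$ of the Fisher informations of $f_a*\cN_t$. Let $\zeta$ be minus the logarithmic gradient of the density of $Y_t$ on $\cW^K$, evaluated at $Y_t$. De Bruijn's identity gives
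$$\frac d{dt}\cD(Y_t)=\frac J8-\frac12\dE\|\zeta\|^2.$$

The orthogonal projection on $\cW$ is $\Pi y=(y+\overline{Wy})/2$. Its diagonal blocks equal half the identity, because $W_{aa}=0$. Integration by parts then gives $\dE\langle\zeta,\Pi\Phi\rangle=J/2$, for the real scalar product. Expanding $\dE\|\zeta-\frac12\Pi\Phi\|^2\ge0$, we obtain
$$\dE\|\zeta\|^2\ge\frac J4+\frac14\dE\|\Pi^\perp\Phi\|^2.$$
Moreover $\liminf_{t\to\infty}\cD(Y_t)\ge0$. Indeed, $h(f_a*\cN_t)\ge K\log(\pi et)$, while $h(Y_t)\le\frac{NK}2\log(2\pi e(t+C))$. It follows that
\begin{equation}\label{eq:heat}
\cD(Y)\ge\frac18\int_1^2\dE\|\Pi^\perp\Phi\|^2\,dt.
\end{equation}

Let $\varphi=-\nabla\log(f*\cN_t)$. On the first class, $\varphi_a\to\varphi$ locally uniformly. On the second class, if there is one, the limit is $y\mapsto\overline{\varphi(\bar y)}$. The functions $\varphi_a$ have uniformly linear growth, because $|\nabla\log(\mu*\cN_t)(y)|\le C(1+|y|+\int|x|\,d\mu)$ for $t\in[1,2]$ and any law $\mu$ \cite[Proposition 2]{PoW}. Also, for large $N$, the mean number of $a$ with $|Y_a|>A$ is at most $CN/A^2$, with $C$ independent of $r$.

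Condition on $Y$ and expand $\Phi$ in Wiener chaoses of $\Gamma'$. The chaoses contribute orthogonally to $\dE\|\Pi^\perp\Phi\|^2$, and for any $u$,
\begin{equation}\label{eq:perp}
\|\Pi^\perp u\|^2=\frac12\Big(\sum_a|u_a|^2-\re\sum_{a,b}W_{ab}\,u_a^Tu_b\Big).
\end{equation}

\medskip\noindent\emph{Case 1: $\kappa$ is not Gaussian.}
Let $u$ be the part of $\Phi$ of degree at least two. For $a\ne b$, the vector $\Gamma'_b$ has correlation $|W_{ab}|$ with a rotation of $\overline{\Gamma'_a}$. Mehler's formula gives
$$|\dE u_a^Tu_b|\le\tfrac12|W_{ab}|^2\big(\dE|u_a|^2+\dE|u_b|^2\big).$$
By \eqref{eq:perp},
$$\dE\|\Pi^\perp u\|^2\ge\frac12\sum_a\Big(1-\sum_b|W_{ab}|^3\Big)\dE|u_a|^2.$$
All terms are non-negative. Since $\sum_b|W_{ab}|^3\le(\sum_b|W_{ab}|^4)^{1/2}$, assumption \eqref{eq:hypW} shows that the bracket is bounded below for a positive proportion of the indices. The function $\varphi$ is not affine, so $\dE|u_a|^2$ is bounded below when $|Y_a|\le A$. Taking $A$ large, we find that the integrand in \eqref{eq:heat} is at least $cN$.

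\medskip\noindent\emph{Case 2: $\kappa$ is Gaussian and not circular.}
Then $\varphi(y)=Dy+E\bar y$ for matrices $D$ and $E\ne0$. In the case of a single class, $E$ is real, because $\kappa$ is invariant under conjugation. Let
$$u_a=\sqrt t\,\big(D_a\Gamma'_a+E_a\overline{\Gamma'_a}\big)$$
be the part of $\Phi$ of degree one. By \eqref{eq:perp},
$$\dE\|\Pi^\perp u\|^2=\frac t4\sum_{a,b}\Big(|W_{ab}|^2\|D_a-\bar D_b\|_F^2+\|W_{ab}E_a-\bar W_{ab}\bar E_b\|_F^2\Big).$$
Suppose that $W_{ab}\ne0$ and $|Y_a|,|Y_b|\le A$. Then $E_a$ and $\bar E_b$ converge uniformly to the same limit, which is $E$ or $\bar E$. The other pairs carry on average at most $CN/A^2$ of the total weight $\sum|W_{ab}|^2$. Finally,
$$\sum_{a,b}|W_{ab}-\bar W_{ab}|^2=2(N-\re\tr W^2)\ge cN$$
by \eqref{eq:hypW}. For large $A$, the integrand in \eqref{eq:heat} is again at least $cN$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gauss}}

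We have $\dE K=2R$ and
$$\dE\sum_{|\lambda_k|\le R}\Big|\frac1n\sum_x\psi_k(x)\Big|^2=\frac{2R}n.$$
Put $w_n=\re(e^{-2i\theta}\tr(Q^TQ)/n)$, and pass to a subsequence along which $(K,\kappa_n,w_n)$ converges in law to some $(K,\kappa,w)$. Almost surely, $w<1$ and $\kappa$ is centered. Each $\lambda_k$ lies in $[-R,R]$ with probability $2R/n$ given $\sigma$. So Lemma~\ref{le:ui} shows that second moments pass to the limit. By orthogonality of the $\psi_k$, we get $\int yy^*d\kappa=I$ almost surely. It remains to prove that $\kappa$ is a circular Gaussian law.

Suppose not. Choose a point $(K,\kappa,w)$ in the support of the limit law, with $w<1$ and with $\kappa$ centered but not circular Gaussian. Take neighbourhoods of this point that shrink slowly enough. We obtain events of probability at least $1/n$ on which $(K,\kappa_n,w_n)$ converges uniformly to this point. We may also require that, on these events, the averages over $x$ of the quantities in \eqref{eq:return} tend to $0$. By Fubini's theorem, we can fix $\theta=\theta(n)$ and keep a set $\mathcal A$ of values of $\sigma$ of probability at least $1/n$.

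If $\beta=1$, take $N=n$ and $W=e^{-i\theta}Q$. The vectors $e^{-i\pi\lambda_k/n}\psi_k$ lie in $\cW$. If $\beta=2$, take $N=2n$,
$$W=e^{-i\theta}\begin{pmatrix}0&Q^T\\Q&0\end{pmatrix},\qquad\text{the matching }\begin{pmatrix}0&M\\M^T&0\end{pmatrix},$$
and the vectors $(\psi_k,\overline{e^{-i\theta}Q\psi_k})\in\cW$. Here $U$ is block diagonal, and its blocks are $e^{-i\theta}P$ and a permutation conjugate of its transpose. In both models, \eqref{eq:hypW}, (i) and (ii) hold. This contradicts Proposition~\ref{prop:ent}. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:end}

Under the joint law of $(\sigma,\theta)$, the process $\xi_\theta$ is stationary with intensity one. Pass to a subsequence along which it converges in law to a process $\xi$, with points $(\ell_k)$ counted with multiplicity. This limit is stationary, with intensity at most one. We first show that it is $\Sine_\beta$.

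Define the Hermitian matrix
$$H=-iG(e^{-i\theta})=\frac1n\sum_k\cot(\pi\lambda_k/n)\,\psi_k\psi_k^*.$$
By \eqref{eq:cayley}, $\Sigma=\Sigma(e^{-i\theta})$ is the Cayley transform of $H_{SS}$. If $\Sigma$ has eigenvalues $e^{i\vartheta_j}$, then $H_{SS}$ has eigenvalues $\cot(\vartheta_j/2)$.

Let $(g_k)$ be independent vectors in $\dC^m$, independent of $\xi$. For $\beta=2$, their coordinates are independent standard complex Gaussian variables $\gamma_1,\dots,\gamma_m$. For $\beta=1$, they have the form $(\gamma_1,\bar\gamma_1,\gamma_2,\bar\gamma_2,\dots)$. In both cases $\dE g_kg_k^*=I$. Put
$$H_{m,\eta}=\sum_k\phi_\eta(\ell_k)\,g_kg_k^*,\qquad\phi_\eta(\ell)=\frac{\eta^2}{\pi\ell(\ell^2+\eta^2)}.$$

\begin{lemma}\label{le:lim}
For fixed $m$, the matrix $H_{SS}$ as $n\to\infty$ and the matrix $H_{m,\eta}$ as $\eta\to\infty$ converge in law to the same limit $H_m$.
\end{lemma}

\begin{proof}
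Let $r=1-2\pi\eta/n$. With $\im G=(G-G^*)/2i$, we have
$$H-\im G(re^{-i\theta})=\sum_k\frac{\cot(\pi\lambda_k/n)}n\cdot\frac{(1-r)^2}{|1-re^{2\pi i\lambda_k/n}|^2}\ \psi_k\psi_k^*.$$
The coefficient converges to $\phi_\eta(\lambda_k)$, and it is bounded by $C\eta^2/|\lambda_k|^3$. So the terms with $|\lambda_k|>R$ contribute $O(m\eta^2/R^2)$ in mean to the $S\times S$ block. Proposition~\ref{prop:gauss} applies to the other terms, and shows that this block converges in law to $H_{m,\eta}$. By Proposition~\ref{prop:local}, $(\im G)_{SS}$ vanishes in probability as $n\to\infty$ and then $\eta\to\infty$. The Prokhorov distance between the laws of $H_{SS}$ and $H_{m,\eta}$ thus vanishes in the same limit. Both families of laws are therefore Cauchy, and they have the same limit.
\end{proof}

\begin{lemma}\label{le:haar}
The eigenvalues of the limit of $\Sigma$ follow the circular ensemble of size $m$ and index $\beta$.
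\end{lemma}

\begin{proof}
We keep the notation $\Sigma$ and $W$ for the limits. The mean value property and Lemma~\ref{le:scat} give $\dE(\det\Sigma)^j=0$ for all $j\ge1$. So $\det\Sigma$ is uniform on the circle.

Let $\beta=2$. By Lemma~\ref{le:lim}, the law of $\Sigma$ is invariant under unitary conjugation. The unitary matrices $A$ such that $A\Sigma$ has the law of $\Sigma$ therefore form a closed normal subgroup. It contains the permutation matrices by Lemma~\ref{le:scat}, so it contains $SU(m)$. Since the determinant is uniform, $\Sigma$ is Haar distributed.

Let $\beta=1$. Let $\mathcal G$ be the closed group of unitary matrices $A$ such that $AWA^T$ has the law of $W$. The group
$$\mathcal O=\{O\in U(m):O^TM_0O=M_0\}$$
is a conjugate of $O(m)$, is stable under complex conjugation, and preserves the law of $g_k$. Conjugating $\Sigma=M_0W$ by $O\in\mathcal O$ changes $W$ into $\bar OW\bar O^T$. Hence $\mathcal G$ contains $\mathcal O$. It also contains the permutation matrices.

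Under $\mathcal O$, the Lie algebra $\mathfrak u(m)$ is the sum of $\mathfrak{so}(m)$, the scalars, and one irreducible summand not isomorphic to any part of the other two. So the Lie algebra of $\mathcal G$ either contains $\mathfrak{su}(m)$ or lies in $\mathfrak{so}(m)\oplus i\dR$. In the second case $\mathcal G$ normalizes $\mathfrak{so}(m)$, and hence preserves the form $M_0$ up to a scalar. This fails for a transposition that changes the matching. Therefore $\mathcal G\supset SU(m)$.

The group $SU(m)$ acts transitively on the symmetric unitary matrices of a given determinant. Since the determinant is uniform, $W$ is a COE matrix. Write $M_0=A_0A_0^T$ with $A_0$ unitary. Then $\Sigma$ is conjugate to the COE matrix $A_0^TWA_0$.
\end{proof}

We now compute the extreme eigenvalues of $H_m/m$ in two ways. For $R>0$, write
$$H_{m,\eta}=\sum_{|\ell_k|\le R}\phi_\eta(\ell_k)g_kg_k^*+c_{\eta,R}\,I+E,\qquad c_{\eta,R}=\sum_{|\ell_k|>R}\phi_\eta(\ell_k).$$
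Given $\xi$, the matrix $E$ is a sum of independent centered terms. Hence
$$\dE\|E\|_F^2\le Cm^2\,\dE\sum_{|\ell_k|>R}\ell_k^{-2}\le Cm^2/R.$$
The scalar $c_{\eta,R}$ does not depend on $m$. It is tight as $\eta\to\infty$, by Lemma~\ref{le:lim} with $m=4$. Also $\phi_\eta(\ell)\to1/(\pi\ell)$, and the vectors $g_k/\sqrt m$ become orthonormal as $m\to\infty$.

Let $\eta$, then $m$, then $R$ tend to infinity. By Weyl's inequalities, the largest and smallest eigenvalues of $H_m/m$ converge jointly in law to the ordered positive and negative terms of $(1/(\pi\ell_k))_k$, completed by zeros if necessary.

On the other hand, by Lemma~\ref{le:haar}, these eigenvalues are $m^{-1}\cot(\vartheta_j/2)$, where the points $m\vartheta_j/2\pi$ converge in law to $\Sine_\beta$. Their limit is thus the image of $\Sine_\beta$ under $\ell\mapsto1/(\pi\ell)$. We conclude that $\xi$ is $\Sine_\beta$.

It remains to remove the average over $\sigma$. The law of $\xi_\theta$ given $\sigma$ is a random stationary law, and these random laws form a tight family. Any limit point is a random stationary law whose mean is the law of $\Sine_\beta$. An ergodic law is extremal among stationary laws. So the limit point equals the law of $\Sine_\beta$ almost surely. This proves Theorem~\ref{th:main}. \qed

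\section{Proof of corollaries}

\subsection{Proof of Corollary \ref{cor:gap}}

By passing to subsequences, we may assume that the law of $\xi_\theta$ given $\sigma$ converges almost surely to that of $\Sine_\beta$. Let $\chi\ge0$ be continuous and compactly supported, with integral one. Then $\int\chi\,d\xi_\theta$ has conditional mean one, as does its limit, so it is uniformly integrable.

Let $\phi$ be bounded and continuous. Sum $\chi(\ell)\phi(\text{gap following }\ell)$ over the points $\ell$ of $\xi_\theta$. This functional is dominated by a multiple of $\int\chi\,d\xi_\theta$, and it is almost surely continuous at $\Sine_\beta$. Its mean over $\theta$ is the average of $\phi$ over the $n$ gaps on the circle. This average therefore converges to $\int\phi\,d\mu_\beta$. \qed

\subsection{Proof of Theorem \ref{th:qg}}

We use the equidistribution argument of \cite{BG}, and then compare zeros with eigenangles, in the spirit of \cite{BW}. For a diagonal unitary matrix $D$ that is constant on edges, let $\zeta(D)$ be the point measure of the zeros of $\det(I-U(s))$, where
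$$U(s)=\exp(2\pi is\Lambda/\tr\Lambda)\,DP.$$
It depends continuously on $D$, by Hurwitz's theorem. The point measure in the statement is $\zeta(e^{ik\Lambda})$. The lengths are almost surely rationally independent. By Weyl's equidistribution theorem, the spectral average exists and equals the mean of $F(\zeta(D))$, where $D$ has independent uniform phases on the edges. Given $(\sigma,\Lambda)$, the process $\zeta(D)$ is stationary. By the extremality argument above, it suffices to prove that $\zeta(D)$ converges in law to $\Sine_\beta$.

If $\beta=2$, then $DP=M(D'Q)$. If $\beta=1$, we may write $D_{xx}=D'_{xx}D'_{\sigma(x)\sigma(x)}$, and then $DP$ is diagonally conjugate to $M(D'QD')$. In both cases, $D'$ is a diagonal matrix of independent uniform phases, independent of $\sigma$. Theorem~\ref{th:main} and Lemma~\ref{le:ui} hold for every admissible sequence of matrices, so they apply to $DP$. The law of $DP$ is invariant under multiplication by a phase, so no further average over $\theta$ is needed.

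Let $e^{2\pi i\lambda_k(s)/n}$ be the analytic eigenvalue branches of $U(s)$, with the $\lambda_k$ extended $n$-periodically. For the corresponding eigenvectors, with $\|\psi_k\|^2=n$,
$$\lambda_k'(s)=\frac1{\tr\Lambda}\sum_x\Lambda_{xx}|\psi_k(x)|^2.$$
These speeds are bounded above and below by positive constants.

For fixed $s$ and given $\sigma$, the matrix $U(s)$ has the law of $DP$ and is independent of $\Lambda$. For simple eigenvalues, split the last sum according to whether $|\psi_k(x)|\le A$. The law of large numbers handles the first part, and Lemma~\ref{le:ui} handles the second. The mean number of multiple eigenvalues in a bounded window tends to $0$, since the limit is simple and the counts are uniformly integrable. Thus, for all $R$ and $T$,
$$\dE\int_{-T}^T\sum_{k:\,|\lambda_k(s)|\le R}|\lambda_k'(s)-1|\,ds\longrightarrow0.$$
On bounded windows, we therefore have $\lambda_k(s)=\lambda_k(0)+s+o(1)$ uniformly, in probability. The points of $\zeta(D)$ are the zeros of these branches, namely $-\lambda_k(0)+o(1)$. They converge to the reflection of $\Sine_\beta$, which has the law of $\Sine_\beta$. \qed

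\end{document}
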